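\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{alg}{Algorithm}

\newcommand{\E}{\mathbb{E}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\len}{\mathrm{len}}
\newcommand{\un}{\mathrm{un}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\perm}{\textsc{Permutation}}
\newcommand{\local}{\textsc{Local}}
\newcommand{\follow}{\textsc{Follow}}
\newcommand{\tilt}{\textsc{TiltAndFollow}}

\begin{document}

\title{\perm{} with a Random Tilt:\\ Online Matching in Doubling Metrics is $(\log k)^{1/2+o(1)}$-Competitive}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
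In online metric matching, $k$ servers are known in advance, and each arriving client must be assigned for good to a free server so as to keep the total distance small. For metrics of bounded doubling dimension, the best published competitive ratio is the $O(\log k)$ bound of Gupta and Lewi from 2012. The best lower bound is $\Omega(\sqrt{\log k})$, which holds already on the line.

We show that the lower bound has the right exponent. We give a randomized algorithm, using no recourse, that is $(\log k)^{1/2+o(1)}$-competitive in every metric of bounded doubling dimension, for adversarial clients in adversarial order. The algorithm runs versions of the classical \perm{} algorithm that may reject clients and whose costs are tilted by a random Lipschitz function. The tilt makes optimal solutions at consecutive distance scales nearly agree, and the disagreements form much cheaper instances that we solve recursively. The argument uses no linear structure, only the packing property of the metric.
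\end{abstract}

\section{Introduction}

We study the following problem, introduced by Kalyanasundaram and Pruhs~\cite{KP93} and by Khuller, Mitchell and Vazirani~\cite{KMV94}.

\begin{problem}[Online metric matching]
A multiset $S$ of $k$ servers in a metric space $(X,d)$ is given. At most $k$ clients $c_1,c_2,\dots\in X$ then arrive one at a time. Each must be matched at once, and permanently, to a server that is still free. The cost is the sum of the distances between matched pairs.
\end{problem}

A randomized algorithm is \emph{$\alpha$-competitive} if, on every input fixed in advance, its expected cost is at most $\alpha\cdot\OPT$, where $\OPT$ is the cost of an optimal offline matching. The deterministic algorithm \perm{} of~\cite{KP93,KMV94} has ratio $2k-1$, which is optimal without randomness. With randomness, the published bounds for general metrics are $O(\log^2 k)$~\cite{BBGN14} and $\Omega(\log k)$~\cite{MNP06}.

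The $\Omega(\log k)$ bound needs many points that are pairwise equidistant. Such configurations do not occur on the line, in the plane, or in other low-dimensional spaces, which are usually modeled as follows.

\begin{definition}
A metric has \emph{doubling dimension} at most $\delta$ if every ball can be covered by $2^\delta$ balls of half the radius.
\end{definition}

Gupta and Lewi~\cite{GL12} gave an $O(\log k)$-competitive algorithm for constant $\delta$. No better ratio has been published, even for the line. Gupta, Krishnaswamy and Sandeep~\cite{GKS20} pointed to this barrier as a motivation for allowing recourse, and showed that reassignments give a constant ratio on the line. Peserico and Scquizzato~\cite{PS23} then proved that without recourse every randomized algorithm for the line has ratio $\Omega(\sqrt{\log k})$. This leaves the question: \emph{is a logarithmic ratio necessary in low-dimensional spaces when decisions are irrevocable?} We show that it is not.

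\begin{theorem}\label{thm:main}
Let $(X,d)$ have doubling dimension at most $\delta$, where $\delta\ge1$. Let $\Delta$ be the aspect ratio of the set of server locations, and put $L=16+\log\min\{k,\Delta\}$ and $\kappa=\log\log L$. There is a randomized algorithm for online metric matching with competitive ratio
\[
\sqrt{L}\cdot 2^{O(\kappa(\delta+\kappa))}.
\]
\end{theorem}

The line has doubling dimension $1$. Together with the lower bound of~\cite{PS23}, the theorem therefore determines the exponent.

\begin{corollary}
For every fixed $\delta\ge 1$, the optimal randomized competitive ratio over metrics of doubling dimension at most $\delta$ is $(\log k)^{1/2+o(1)}$. The same holds when $\delta=o(\log\log k/\log\log\log k)$.
\end{corollary}

Theorem~\ref{thm:main} covers all normed spaces of fixed dimension, but it is not a Euclidean statement. Some doubling metrics on $k$ points need distortion $\Omega(\sqrt{\log k})$ to embed into Euclidean space of any dimension~\cite{GKL03}, and that loss would cancel the whole improvement.

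Here is the idea. An instance has $J=O(\log k)$ relevant distance scales, and a tree embedding pays $O(\OPT)$ at each of them. We can afford to pay this at only $m\approx\sqrt J$ scales. We partition the space into cells at $m$ evenly spaced scales, and a client stays in its cell until the cell is full. The difficulty is to decide where to send a client whose cell is full.

To decide, we run \perm{} inside each cell and let it reject clients for a penalty. The clients it rejects and the servers it leaves free form a new instance, which spans only about $J/m$ scales. We solve this instance recursively and use the solution as a \emph{guide}. Following the guide lazily costs a constant times the guide's cost, plus $O(\OPT)$ per partition on average.

Each of the $m$ new instances could still have optimum $\Omega(\OPT)$. A cell may have two nearly optimal solutions that leave very different servers free, and \perm{} may pick the one that is wrong at the next scale. To prevent this, we add $f(s)-f(c)$ to the cost of each pair $(c,s)$, where $f$ is a sum of random functions, one for each \emph{coarser} partition. Suppose the solutions at two consecutive scales disagree. Then one more random function, of slope $a$, would lower the optimum by about $a$ times their disagreement. These decreases telescope to $O(\OPT)$. Since $m$ independent slopes add up to about $a\sqrt m$, we can take $a\approx1/\sqrt m$. The new instances then have total optimum about $\sqrt m\cdot\OPT$. Up to logarithmic factors the ratio satisfies $T(J)\le m+\sqrt m\,T(J/m)$, which gives $T(J)=J^{1/2+o(1)}$.

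\subsection{Related Work}

The closest earlier result is that of Gupta and Lewi~\cite{GL12}. Gor, Roy and Varadarajan~\cite{GRV26} recently gave another $O(\log k)$-competitive algorithm for doubling metrics, also through trees of bounded degree. On the line, Raghvendra~\cite{Rag18} achieved $O(\log k)$ deterministically. Lower bounds of $\Omega(\log k)$ on the line are known for restricted classes of algorithms, such as local symmetric ones~\cite{AFT18}. A 2021 preprint (arXiv:2105.12086) announced such a bound for all algorithms. That claim is incompatible with Theorem~\ref{thm:main}, and later work such as~\cite{Har26} lists $\Omega(\sqrt{\log k})$ as the known bound.

With recourse, a constant ratio on the line is possible with $O(\log k)$ amortized reassignments~\cite{GKS20,MN20}. Harada~\cite{Har26} reduced this to $O(\sqrt{\log k})$. Both~\cite{MN20} and~\cite{Har26} group distance scales into blocks, as we do. For i.i.d.\ clients, constant ratios are now known in all metrics~\cite{FMV26,FK26}.

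Several of our tools are borrowed. Nested optimal server sets come from~\cite{KP93,KMV94}. Designing an algorithm with paid reassignments and then removing them follows~\cite{BBGN14}. Lemma~\ref{lem:guests} is a form of the random subtree algorithm of~\cite{GL12}. Our random partitions are standard~\cite{GKL03}, and our random functions are built from the bumps in Assouad's embedding~\cite{Ass83}. Summing random contributions over scales and then enforcing a Lipschitz bound is reminiscent of the lower bound of Ajtai, Koml\'os and Tusn\'ady~\cite{AKT84}. Perturbing costs to stabilize an optimum is the principle behind the isolation lemma~\cite{MVV87} and follow-the-perturbed-leader~\cite{KV05}.

\subsection{Outline}

Section~\ref{sec:prelims} collects notation and basic tools. Section~\ref{sec:perm} describes \perm{} with tilts and rejections, and Section~\ref{sec:follow} shows how to follow a guide. Section~\ref{sec:main} presents the full algorithm and proves Theorem~\ref{thm:main}. Two routine probability estimates are proved in Appendix~\ref{app:proofs}.

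\section{Preliminaries}\label{sec:prelims}

Logarithms are in base $2$, and $A\lesssim B$ means $A\le 2^{O(\delta)}B$. An \emph{$r$-net} of a set is a maximal subset with pairwise distances greater than $r$. The doubling property is used only through the following \emph{packing bound}: for $0<r\le R$, a set of diameter at most $R$ has at most $(4R/r)^\delta$ points with pairwise distances greater than $r$.

We move each client to its nearest server location. This costs at most $\OPT$ and at most doubles the optimum. From now on $X$ is therefore the finite set of server locations.

Subroutines may receive more clients than they have servers. By convention, an algorithm with server set $S$ serves the first $|S|$ clients and ignores the rest. For a partial matching $M$ between clients and servers, $\len(M)$ is its total length and $\un(M)$ is the number of clients it leaves unmatched. For $h>0$ we write
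\[
\|M\|_h=\sum_{(c,s)\in M:\ d(c,s)>0}\bigl(d(c,s)+h\bigr).
\]

For multisets $A,B$ of equal size, $W(A,B)$ is the minimum length of a perfect matching between them. It satisfies the triangle inequality, and $W(A+x,B+x)=W(A,B)$. A \emph{moving algorithm} chooses, online, a set $U_t$ of $t$ servers after the $t$-th client, and pays $W(U_{t-1}+c_t,U_t)$. Any procedure that reassigns clients and pays for the distances they travel is a moving algorithm of no greater cost. The next lemma shows that moving gives no extra power.

\begin{lemma}\label{lem:lazy}
Every moving algorithm can be turned into an irrevocable online algorithm whose cost is no greater. Moreover, if a client comes with a named server at its own location, the new algorithm can be made to use that server whenever it is free.
\end{lemma}

\begin{proof}
Let $V_t=S\setminus U_t$, and let $F_t$ be the free set of the new algorithm, so $F_0=V_0$. In step $t$ the moving algorithm pays $w_t=W(U_{t-1}+c_t,U_t)=W(V_{t-1},V_t+c_t)$. Hence $W(F_{t-1},V_t+c_t)\le W(F_{t-1},V_{t-1})+w_t$. Assign $c_t$ to its partner $s$ in an optimal matching between $F_{t-1}$ and $V_t+c_t$. Any free server at the location of $c_t$ can be taken as this partner. Then
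\[
d(c_t,s)+W(F_t,V_t)\le W(F_{t-1},V_{t-1})+w_t,
\]
and we sum over $t$.
\end{proof}

In a doubling metric, a single client can keep finding free servers in a region at a total cost proportional to the region's diameter.

\begin{lemma}\label{lem:guests}
Let $Q$ be a set of diameter at most $R$ with servers $S$. Over time, servers become permanently \emph{blocked}, and \emph{guests} arrive at points of $Q$. Suppose that this schedule is fixed in advance, and that the number of blocked servers plus the number of guests never exceeds $|S|$. A randomized online rule can keep the guests on distinct unblocked servers so that each guest travels an expected distance $\lesssim R$.
\end{lemma}

\begin{proof}
Choose an integer $K\lesssim1$ with $H:=1+\delta\ln(8K)\le K/2$. Using an $R/(2K)$-net, split $Q$ into at most $(8K)^\delta$ parts of diameter at most $R/K$. Split the parts recursively down to single points. Each guest independently puts the parts of every split in uniformly random order. This orders the servers lexicographically, with a fixed order at each single point. A server is \emph{available} to a guest if it is neither blocked nor held by an earlier guest. Every guest always holds its first available server.

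A guest leaves a server only when it becomes blocked or is taken by an earlier guest. So the set available to a given guest shrinks over time, and it is independent of that guest's order. Fix this sequence of sets. We show by induction on the depth of the splitting that the guest travels at most $KR$ in expectation, from any starting point and time.

The guest enters a part only if that part outlasts all parts preceding it in the order. The expected number of such records is at most $H$. Reaching a part costs at most $R$. The order inside the part is independent of the time of entry, so by induction the stay there costs at most $K\cdot R/K$ in expectation. The total is at most $2HR\le KR$.
\end{proof}

This gives a simple algorithm, \local{}. At each point, the first clients to arrive block the servers located there, and all further clients at that point are guests. For any partial matching $M$, the number of guests is at most $\un(M)$ plus the number of edges of $M$ of positive length. By Lemmas~\ref{lem:lazy} and~\ref{lem:guests}, \local{} pays $\lesssim R$ per guest in expectation on a set of diameter at most $R$.

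Finally, we need random partitions. The proof is in Appendix~\ref{app:proofs}.

\begin{lemma}\label{lem:partition}
For every $Q\subseteq X$ and $R>0$ there is a random partition of $Q$ into sets of diameter at most $R$ with two properties. Any two points $x,y$ are separated with probability $\lesssim d(x,y)/R$. Every ball of radius $R$ meets $\lesssim1$ of the sets.
\end{lemma}

\section{The \perm{} algorithm with tilts and rejections}\label{sec:perm}

Let $f$ be a $1$-Lipschitz function, called the \emph{tilt}, and let $P>0$ be a \emph{penalty}. The tilted cost of a partial matching $M$ is
\begin{equation}\label{eq:cost}
\cost_{f,P}(M)=\sum_{(c,s)\in M}\bigl(2d(c,s)+f(s)-f(c)\bigr)+P\cdot\un(M).
\end{equation}
The term of an edge lies between its length and three times its length. We call unmatched clients \emph{rejected}.

\begin{lemma}\label{lem:nested}
One can maintain a partial matching that minimizes $\cost_{f,P}$ so that each arrival has one of two effects.
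\begin{enumerate}
\item One server joins the set of used servers, and the set of rejected clients is unchanged.
\item One client, possibly an old one, joins the set of rejected clients, and the set of used servers is unchanged.
\end{enumerate}
\end{lemma}

\begin{proof}
Give each client a private dummy server of cost $P$, so that all clients are matched. Let $M$ be the current optimum, and let $M'$ be an optimum after a client $c$ arrives. One component of $M\triangle M'$ is a path from $c$ to a server that $M$ does not use. Every other component can be exchanged in $M$ and also in $M'$, so exchanging it does not change the cost. Thus augmenting $M$ along the path gives an optimum. It uses all the servers of $M$ and one more, which is either real or a dummy.
\end{proof}

We call this procedure $\perm(f,P)$. It serves no clients. We use it only to produce a new sequence of clients, and we run it on all the clients it is given.

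\begin{definition}[Relocated clients]
If the arrival of $c_t$ adds a server $s$ to the used set, the \emph{relocated client} $x_t$ is located at $s$ and has $s$ as its named server. If the arrival causes the rejection of a client $z$, then $x_t$ is located at $z$ and has no named server.
\end{definition}

Named clients can all be matched at zero cost. What remains of the relocated instance is to match the rejected clients to the servers that $\perm(f,P)$ leaves free.

\section{Following a guide}\label{sec:follow}

Let $v\subseteq X$ be partitioned into \emph{cells} of diameter at most $R$, so that every ball of radius $R$ meets $\lesssim1$ cells. Write $S_w$ for the servers in a set $w$. Suppose that at most $|S_v|$ clients arrive in $v$. We run $\perm(f,P)$ separately in each cell, so $x_t$ lies in the same cell as $c_t$. Let $A_t$ be the set of servers used by these runs at time $t$.

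A \emph{guide} is an online algorithm that matches $x_1,x_2,\dots$ to $S_v$ and uses a client's named server whenever it is free. We will use the guide to assign each actual client to a cell. A cell $w$ is \emph{full} once $|S_w|$ clients have been assigned to it.

\begin{alg}[\follow]
Maintain one \emph{token} for each rejected client. A token has two positions, its \emph{lead} and its \emph{base}. The \emph{load} of a cell $w$ is $|A_t\cap w|$ plus the number of bases in $w$. When $c_t$ arrives:
\begin{enumerate}
\item Let $g$ be the server that the guide assigns to $x_t$.
\item If $x_t$ has no named server, create a token with base and lead at $x_t$, and move its lead to $g$. If $x_t$ has a named server $s\ne g$, move the lead that sits on $s$ to $g$.
\item Let $w$ be the cell of $c_t$. While the load of $w$ exceeds $|S_w|$, pick a token with its base in $w$ and its lead outside $w$. Move the base to the lead, which we call a \emph{jump}, and let $w$ be the cell of the new base.
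\item Assign $c_t$ to $w$.
\end{enumerate}
\end{alg}

A client assigned to a cell other than its own is \emph{exported}.

\begin{lemma}\label{lem:follow}
\follow{} never assigns a client to a full cell, and it exports a client only if the client's own cell is full. Let $n$ be the number of rejected clients and $G$ the cost of the guide. The number of exported clients is $\lesssim n+G/R$. The sum, over exported clients, of the distance to the farthest point of the assigned cell is $\lesssim Rn+G$.
\end{lemma}

\begin{proof}
By induction, the servers used by the guide are those of $A_t$ together with one further server under each lead. This shows that step~2 is well defined, and that the leads travel a total distance $G$. It also gives
\[
|A_t\cap w|+\#\{\text{leads in }w\}\le|S_w|,
\]
so an overloaded cell contains the base of a token whose lead is elsewhere. A token jumps at most once per arrival, so step~3 terminates.

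An arrival raises the load of the client's cell by one, and each jump passes this unit on from a cell that was already full. Hence, after each arrival, the load of a cell equals the number of clients assigned to it and is at most $|S_w|$. This proves the first sentence of the lemma.

We now count jumps. Let $n_w$ be the number of tokens whose lead is ever in $w$, counting the starting position. The positions of a lead that travels a distance $\ell$ are covered by $1+\ell/R$ balls of radius $R$. Therefore $\sum_w n_w\lesssim n+G/R$.

At most $n_w$ jumps into $w$ are the first jump of their token into $w$. Consider any other jump into $w$. Its token earlier jumped out of $w$, when $w$ was full and the lead was outside $w$. Between these two jumps, the lead moved onto a server of $w$ that was free for the guide. Different repeated jumps give different such moves, and all these moves occur after $w$ first became full. At the moment $w$ first became full, the number of its servers that were free for the guide was
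\[
|S_w|-|A_t\cap w|-\#\{\text{leads in }w\}=\#\{\text{bases in }w\}-\#\{\text{leads in }w\}\le n_w .
\]
So there are at most $2n_w$ jumps into $w$, and $\lesssim n+G/R$ jumps in all. Every export involves at least one jump.

If an export involves $j$ jumps, the distance from the client to any point of its assigned cell is at most $(j+1)R$ plus the lengths of these jumps. A base always moves to the current position of its lead, so the total length of all jumps is at most $G$. The last claim follows.
\end{proof}

\section{Online matching in doubling metrics}\label{sec:main}

We prove the following statement by induction. It compares the algorithm with partial matchings, because a cell may receive more clients than it has servers.

\begin{theorem}\label{thm:scales}
Let $Q\subseteq X$ have diameter at most $D$, and let $J\ge1$ be an integer. There is a randomized online algorithm $\tilt(Q,D,J)$ for servers and clients in $Q$ such that, for every client sequence and every partial matching $M^*$, its expected cost is at most
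\[
F(J)\Bigl(\sqrt J\,\|M^*\|_{D/2^J}+D\cdot\un(M^*)\Bigr).
\]
Here $1\le F(J)\le 2^{O(\kappa(\delta+\kappa))}$ with $\kappa=\log\log(J+16)$.
\end{theorem}

For $J\le100$ we use \local{}, which gives $F(J)\lesssim1$. Assume from now on that $J>100$, and set
\[
m=\lceil\sqrt J\rceil\ge11,\qquad R_i=D\cdot2^{-m(m-i)},\qquad P_i=R_i/m\qquad(0\le i\le m).
\]
Thus $R_m=D$, $R_{i+1}=2^mR_i$, and $R_0\le D/2^J$.

\subsection{Algorithm \tilt}

\paragraph{Cells.} The only level-$m$ cell is $Q$. For $i=m-1,\dots,0$, draw an independent partition of $Q$ from Lemma~\ref{lem:partition} with $R=R_i$. The level-$i$ cells are the intersections of its sets with the level-$(i+1)$ cells. Two points lie in different level-$i$ cells with probability $\lesssim\sum_{j\ge i}d(x,y)/R_j\lesssim d(x,y)/R_i$. A ball of radius $R_i$ meets $\lesssim1$ children of any given level-$(i+1)$ cell.

\paragraph{Tilts.} Let $b=\lceil\log m\rceil+2$, and let
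\[
a=\frac{a_0}{\sqrt m\,\log m},
\]
where $a_0=2^{-O(\delta)}$ is sufficiently small. For each radius $r$, fix an $r$-net $Y_r$ of $Q$. For $0\le i<m$ define
\[
\xi_i(x)=a\sum_{r\in\{R_i,R_i/2,\dots,R_i/2^b\}}\ \sum_{y\in Y_r}\varepsilon_{i,r,y}\,\max\{0,\,2r-d(x,y)\},
\]
where the $\varepsilon_{i,r,y}$ are independent uniform signs, independent of the cells. Let $\zeta_i=\sum_{j=i}^{m-1}\xi_j$, and let
\[
f_i(x)=\min_{y\in Q}\bigl(\zeta_i(y)+d(x,y)\bigr).
\]
Each $f_i$ is $1$-Lipschitz, and $f_m=0$.

\begin{alg}[$\tilt(Q,D,J)$]
For each cell $v$ we define an online algorithm $\mathcal B_v$ for the servers and clients in $v$. The final algorithm is $\mathcal B_Q$. If $v$ has level $0$, then $\mathcal B_v$ is \local{}. If $v$ has level $i+1$, it works as follows.
\begin{enumerate}
\item Run $\perm(f_{i+1},P_i)$ in each child of $v$.
\item Run $\tilt(v,R_{i+1},2m)$, with fresh randomness, on the relocated clients. Use Lemma~\ref{lem:lazy} to make it respect named servers. This is the guide.
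\item Use \follow{} to assign each client to a child $w$. If $w$ is the client's own cell, serve the client by $\mathcal B_w$. Otherwise move it into $w$ and treat it as a guest (Lemma~\ref{lem:guests}), where the blocked servers are those used by $\mathcal B_w$.
\item Make the resulting moving algorithm irrevocable by Lemma~\ref{lem:lazy}.
\end{enumerate}
\end{alg}

The level-$i$ runs of \perm{} use the tilt $f_{i+1}$, which does not depend on $\xi_i$. This independence drives the analysis. We need the following properties of the noise.

\begin{lemma}\label{lem:noise}
Each $\xi_i$ is $\frac12$-Lipschitz and satisfies $|\xi_i|\le R_i$. Consequently $|f_i-f_{i+1}|\le R_i$. If $d(x,y)\le R_i$, then $\xi_i(x)-\xi_i(y)$ is a symmetric random variable with
\[
\E|\xi_i(x)-\xi_i(y)|\ge a\,(d(x,y)-P_i)/8 .
\]
\end{lemma}

\begin{proof}
By the packing bound, at most $16^\delta$ bumps of each radius are nonzero at any point. So $|\xi_i|\le4a16^\delta R_i$, and $\xi_i$ has Lipschitz constant at most $2a16^\delta(b+1)$. Since $b+1\le3\log m$, the first claim holds for small $a_0$. The bound on $f_i-f_{i+1}$ follows from $\zeta_i-\zeta_{i+1}=\xi_i$.

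For the last claim we may assume $d(x,y)\ge P_i$. One of the radii then satisfies $4r\le d(x,y)<8r$. The bump around a point of $Y_r$ nearest to $x$ is at least $r$ at $x$ and vanishes at $y$. The expected absolute value of a sum with independent uniform signs is at least its largest coefficient, which here is at least $ar$.
\end{proof}

\begin{definition}[Good cells]
A level-$i$ cell $w$, where $i<m$, is \emph{good} if
\[
\zeta_{i+1}(x)-\zeta_{i+1}(y)\le d(x,y)/2+P_i/20\qquad\text{for all }x\in w,\ y\in Q.
\]
Otherwise it is \emph{bad}.
\end{definition}

\begin{lemma}\label{lem:good}
Conditioned on the cells, each cell is bad with probability at most $1/m$. On a good level-$i$ cell, $|f_i-f_{i+1}-\xi_i|\le P_i/20$ for every outcome of $\xi_i$.
\end{lemma}

The proof, a union bound, is in Appendix~\ref{app:proofs}.

\subsection{The relocated instances are cheap}

Fix a client sequence and a partial matching $M^*$. For the analysis, append one client at each server that $M^*$ leaves free, and match it to that server. This does not change $\|M^*\|_h$ or $\un(M^*)$, and it cannot reduce the cost of an online algorithm. So we may assume that $M^*$ matches every server. Let $C^*$ be the set of clients it matches, and put
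\[
\mu=\len(M^*),\qquad u=\un(M^*),\qquad \Gamma=\mu+u\sum_{i<m}P_i .
\]
Let $M_i$ be the union of the final matchings of $\perm(f_{i+1},P_i)$ over all level-$i$ cells, each run on all the clients in its cell. Let $n_i=\un(M_i)$. The next lemma is the main step of the proof.

\begin{lemma}\label{lem:key}
For each $i<m$ there is a partial matching $\widehat M_i$ of the level-$i$ relocated clients, depending only on the input, the cells and the noise, with the following properties. Each of its edges lies inside a level-$(i+1)$ cell, at most $n_i$ of its edges have positive length, and
\[
\sum_{i<m}P_i\,\E\, n_i\lesssim\Gamma,\qquad
\sum_{i<m}\E\,\len(\widehat M_i)\lesssim\frac{\Gamma}{a},\qquad
\sum_{i<m}R_{i+1}\,\E\,\un(\widehat M_i)\lesssim m\Gamma+Du .
\]
\end{lemma}

\begin{proof}
We define a potential for each level and show that its increments pay for all three sums.

\medskip\noindent\textbf{The potential.}
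For $0\le i\le m$, let $N_i$ minimize $\cost_{f_i,P_i/2}$ in the instance that contains only the clients $C^*$. Cells play no role here, and we break ties by a fixed rule. Let $\Phi_i$ be this minimum value minus $\sigma(f_i)$, where
\[
\sigma(f)=\sum_{s\in S_Q}f(s)-\sum_{c\in C^*}f(c).
\]
For $1$-Lipschitz $f$, pairing terms along $M^*$ gives $|\sigma(f)|\le\mu$. Comparing $N_i$ with $M^*$ gives $\len(N_i)\le3\mu$ and $\Phi_m\le2\mu$. Since tilted costs are nonnegative, $\Phi_0\ge-\mu$.

In the rest of the proof, $\cost$ and $\un$ refer to the instance with all clients. Deleting the clients outside $C^*$ does not increase the cost of a partial matching. So for every partial matching $H$,
\begin{equation}\label{eq:upper}
\Phi_i\le\cost_{f_i,P_i/2}(H)-\sigma(f_i).
\end{equation}

Fix $i<m$ and abbreviate $P=P_i$, $M=M_i$ and $N=N_{i+1}$. Condition on all cells and on $\xi_{i+1},\dots,\xi_{m-1}$. This determines $M$, $N$, $\Phi_{i+1}$ and the set of good level-$i$ cells, while $\xi_i$ remains random. We build a matching $H$ from $N$ in four steps, and track its cost under $\cost_{f_i,P/2}$.

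\medskip\noindent\textbf{Step 1: change the tilt and the penalty.}
Let $\rho$ be the number of clients of $C^*$ that $N$ rejects. As $|C^*|=|S_Q|$, it also leaves exactly $\rho$ servers free. For any $f$,
\[
\sum_{(c,s)\in N}\bigl(f(s)-f(c)\bigr)-\sigma(f)=\sum_{c\in C^*\text{ rejected}}f(c)-\sum_{s\text{ free}}f(s).
\]
By Lemma~\ref{lem:noise}, replacing $f_{i+1}$ with $f_i$ changes this quantity by at most $2R_i\rho$. Since $P/2+2R_i\le P_{i+1}/4$, we get
\[
\cost_{f_i,P/2}(N)-\sigma(f_i)\le\Phi_{i+1}-P_{i+1}\rho/4+Pu .
\]

\medskip\noindent\textbf{Step 2: delete the edges between cells.}
Suppose $\chi$ edges of $N$, of total length $\Lambda$, join different level-$i$ cells. Deleting them changes the cost by at most $-\Lambda+P\chi/2$. Call the result $N^\circ$. It rejects $\rho+\chi+u$ clients and leaves $\rho+\chi$ servers free.

\medskip\noindent\textbf{Step 3: bad cells.}
For a level-$i$ cell $w$, a subscript $w$ denotes the edges of a matching that lie inside $w$. Let
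\[
B_w=3\,\len(M^*_w)+P\cdot\#\{\text{clients in $w$ not matched by }M^*_w\},\qquad B=\sum_{w\text{ bad}}B_w .
\]
In each bad cell, replace $N^\circ_w$ with $M^*_w$. This changes the cost by at most $B-\Lambda'$, where $\Lambda'=\sum_{w\text{ bad}}\len(N^\circ_w)$. We also record a consequence of the optimality of $M_w$:
\begin{equation}\label{eq:badM}
\len(M_w)+P\cdot\#\{\text{clients in $w$ rejected by }M\}\le B_w .
\end{equation}

\medskip\noindent\textbf{Step 4: good cells.}
Let $K$ be a path component of $M\triangle N^\circ$ in a good cell. Let $x,y$ be its ends, and put $d_K=d(x,y)\le R_i$. To \emph{switch} $K$ is to replace its $N^\circ$-edges with its $M$-edges. Let $e_K\in\{-1,0,1\}$ be the resulting increase in the number of rejected clients.

The reverse switch cannot improve $M$, which is optimal in its cell. So switching $K$ does not increase $\cost_{f_{i+1},P}$, and it changes $\cost_{f_{i+1},P/2}$ by at most $-e_KP/2$.

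For any function $f$, the terms $f(s)-f(c)$ cancel at the interior vertices of $K$. Hence switching changes their sum by $f(x)-f(y)$, for a suitable naming of the ends that does not depend on $f$. Put $T_K=\xi_i(x)-\xi_i(y)$. By Lemma~\ref{lem:good}, switching $K$ changes $\cost_{f_i,P/2}$ by at most
\[
-e_KP/2+P/10+T_K .
\]
We switch $K$ exactly when $T_K\le0$. Different components are vertex-disjoint, so their effects add.

By Lemma~\ref{lem:noise}, the event $T_K\le0$ has probability at least $1/2$, and
\[
\E\bigl[T_K\mathbf 1_{T_K\le0}\bigr]=-\tfrac12\E|T_K|\le-a(d_K-P)/16 .
\]
As $a\le1$, the expected change due to $K$ is at most
\[
-P/8-ad_K/16\quad\text{if }e_K=1,\qquad\qquad P-ad_K/16\quad\text{otherwise.}
\]
Let $A$ be the number of these paths with $e_K=1$. Each of the other paths has an end that is unmatched in $N^\circ$, so there are at most $2\rho+2\chi+u$ of them.

\medskip\noindent\textbf{Telescoping.}
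Let $\Sigma$ be the sum of $d_K$ over the paths in good cells. We combine the four steps with~\eqref{eq:upper} and use $2P\le P_{i+1}/8$. This gives
\begin{equation}\label{eq:step}
\frac{P_{i+1}\rho}{8}+\frac{PA}{8}+\Lambda+\Lambda'+\frac{a\Sigma}{16}\ \le\ \Phi_{i+1}-\E_{\xi_i}\Phi_i+3P\chi+2Pu+B .
\end{equation}
Now remove the conditioning. The matching $N$ is independent of the cells and has length at most $3\mu$, so $P\,\E\chi\lesssim P\mu/R_i=\mu/m$. The numbers $B_w$ do not depend on the noise, so Lemma~\ref{lem:good} gives
\[
\E B\le\frac1m\,\E\sum_wB_w\lesssim\frac1m\Bigl(\mu+Pu+\frac{P\mu}{R_i}\Bigr)\lesssim\frac\mu m+Pu .
\]
Sum~\eqref{eq:step} over $i$ and use $\Phi_m-\Phi_0\le3\mu$. Marking the quantities of level $i$ with a subscript, we obtain
\begin{equation}\label{eq:total}
\sum_{i<m}\E\bigl[P_{i+1}\rho_i+P_iA_i+\Lambda_i+\Lambda'_i+a\Sigma_i+P_i\chi_i+B_i\bigr]\lesssim\Gamma .
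\end{equation}

\medskip\noindent\textbf{The three bounds.}
In a good cell, $M$ rejects $\sum_Ke_K$ more clients than $N^\circ$ does. In bad cells we apply~\eqref{eq:badM}. Thus $Pn_i\le P(\rho+\chi+u+A)+B$, and~\eqref{eq:total} gives the first bound.

To define $\widehat M_i$, let $N^+$ consist of the edges of $N$ that lie inside level-$(i+1)$ cells, and let $\chi^+=|N\setminus N^+|$. There is one relocated client at each server used by $M$. We match it to that server, at zero length. There is also one relocated client at each client $z$ rejected by $M$. Follow the path of $M\triangle N^+$ that starts at $z$, which may consist of $z$ alone. It stays in one level-$(i+1)$ cell, and it ends at a server free in $M$ or at a client rejected by $N^+$. In the first case we match the relocated client to that server. In the second case we leave it unmatched. These paths are vertex-disjoint, so $\widehat M_i$ is a matching, and at most $n_i$ of its edges have positive length.

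Deleting the edges of $N^+\setminus N^\circ$ cuts these paths into single vertices and path components of $M\triangle N^\circ$. For a component in a bad cell, we bound the distance between its ends by its length. The triangle inequality and~\eqref{eq:badM} then give
\[
\len(\widehat M_i)\le\Lambda+\Sigma+\Lambda'+B .
\]
With~\eqref{eq:total}, this is the second bound.

Finally, $\un(\widehat M_i)\le\un(N^+)=\rho+\chi^++u$. We have $R_{i+1}\rho=mP_{i+1}\rho$ and $R_{i+1}\E\chi^+\lesssim\mu$, and also $\sum_{i<m}R_{i+1}\le2D$. With~\eqref{eq:total}, this is the third bound.
\end{proof}

\subsection{Bounding the cost}

\begin{proof}[Proof of Theorem~\ref{thm:scales}]
Let $v$ be a level-$(i+1)$ cell and $w$ one of its children. A full cell stays full, so the clients passed to $\mathcal B_w$ form a prefix of the clients arriving in $w$. We may therefore charge $\mathcal B_w$ its cost on the whole sequence of clients in $w$.

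The blocked servers and the guests in $w$ number at most $|S_w|$ together. Their schedule does not depend on the guests' random orders, so Lemma~\ref{lem:guests} applies. By Lemma~\ref{lem:follow}, exporting clients and moving guests within $v$ has expected cost $\lesssim R_i$ per rejected client, plus $\lesssim1$ times the expected cost of the guide.

Let $G_i$ be the total cost of the guides in all level-$(i+1)$ cells. Put $h=D/2^J$. Since $R_0\le h$, the level-$0$ cells have total expected cost $\lesssim\|M^*\|_h+Du$. Hence the expected cost of $\mathcal B_Q$ is
\begin{equation}\label{eq:alg}
\lesssim\ \|M^*\|_h+Du+\sum_{i<m}\bigl(R_i\,\E\,n_i+\E\,G_i\bigr).
\end{equation}

Once the cells and the noise are fixed, the relocated clients are fixed, and the guides use fresh randomness. Since $2m<J$, we can apply the induction hypothesis to each guide, with the part of $\widehat M_i$ in its cell. The additive term in the norm is $R_{i+1}/2^{2m}\le P_i$. Therefore
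\[
\E\,G_i\le F(2m)\,\E\Bigl[\sqrt{2m}\,\bigl(\len(\widehat M_i)+P_in_i\bigr)+R_{i+1}\un(\widehat M_i)\Bigr].
\]
We have $R_i=mP_i$ and $1/a\lesssim\sqrt m\log m$. By Lemma~\ref{lem:key}, the sum in~\eqref{eq:alg} is
\[
\lesssim F(2m)\bigl(\Gamma\,m\log m+Du\bigr).
\]
Moreover $\sum_{i<m}P_i\le2D/(m2^m)$, so $\Gamma\,m\log m\le\mu\,m\log m+Du$. As $m\le2\sqrt J$ and $\mu\le\|M^*\|_h$, the theorem holds with
\[
F(J)=2^{O(\delta)}\cdot\log J\cdot F\bigl(2\lceil\sqrt J\rceil\bigr).
\]
For $J>100$ we have $2\lceil\sqrt J\rceil\le J^{3/4}$. The recursion thus has depth $O(\kappa)$, and each step contributes a factor $2^{O(\delta+\kappa)}$.
\end{proof}

It remains to choose $D$ and $J$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For the bound in terms of $\Delta$, take $Q=X$, let $D$ be its diameter, and let $J=\lceil\log\Delta\rceil+1$. Every positive distance is at least $D/2^J$. An optimal matching $M^*$ therefore has $\|M^*\|_{D/2^J}\le2\,\OPT$ and $\un(M^*)=0$, and Theorem~\ref{thm:scales} applies.

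For the bound in terms of $k\ge2$, let $J=2\lceil\log k\rceil$, and let $\OPT_t$ be the optimum for the first $t$ clients. While $\OPT_t=0$, we serve clients at their own locations. For a power of two $Z$, \emph{phase $Z$} is the interval of times at which $Z/2<\OPT_t\le Z$. The phases depend only on the input.

Join two points of $X$ if their distance is at most $Z$. Each connected component $Q$ has diameter at most $kZ$. Let $\mathcal A_Z$ run $\tilt(Q,kZ,J)$ in every component, starting from the first client. At the end of phase $Z$, every edge of an optimal matching lies inside a component, so $\mathcal A_Z$ has served all clients. Since $kZ/2^J\le Z/k$, its expected cost up to that time is at most $2F(J)\sqrt J\,Z$.

Now consider the moving algorithm that, during phase $Z$, holds the servers used by $\mathcal A_Z$. Suppose that at time $t$ it passes from phase $Z'$ to phase $Z$. By the triangle inequality through the multiset $\{c_1,\dots,c_t\}$, this step costs at most the cost of $\mathcal A_{Z'}$ up to time $t-1$ plus the cost of $\mathcal A_Z$ up to time $t$. So each $\mathcal A_Z$ is charged at most twice its cost up to the end of its phase. The values $Z$ of the nonempty phases sum to at most $4\,\OPT$. The total expected cost is thus $O(F(J)\sqrt J)\cdot\OPT$, and Lemma~\ref{lem:lazy} makes the algorithm irrevocable.

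The servers determine both $k$ and $\Delta$, so we can choose the better of the two algorithms in advance.
\end{proof}

\section{Conclusion and Open Questions}

We have shown that the randomized competitive ratio of online matching in doubling metrics is $(\log k)^{1/2+o(1)}$. A factor of $2^{O((\log\log\log k)^2)}$ still separates our bound from the lower bound. It arises because each step of the recursion loses a factor of order $\log m$. Is $O(\sqrt{\log k})$ achievable in every doubling metric?

Our result does not settle whether $O(\log k)$ is achievable in general metrics. The cost of a guest, the number of cells that a lead can visit, and the size of the noise all depend on the dimension. It would be interesting to combine random tilts with a separate treatment of the scales at which balls grow quickly. Finally, one may ask whether tilts also reduce the number of reassignments needed for a constant ratio in doubling metrics, in the recourse model of~\cite{GKS20}.

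\appendix

\section{Proofs for Sections~\ref{sec:prelims} and~\ref{sec:main}}\label{app:proofs}

\begin{proof}[Proof of Lemma~\ref{lem:partition}]
Fix an ordered $R/4$-net of $Q$, and draw $r$ uniformly from $[R/4,R/2]$. Assign each point to the first net point within distance $r$ of it. The resulting sets have diameter at most $R$.

If $x$ and $y$ are separated, then some net point is within distance $r$ of exactly one of them. That net point is within $R/2$ of $x$ or of $y$, which leaves at most $2\cdot16^\delta$ candidates. For each candidate, the event has probability at most $4d(x,y)/R$.

A ball of radius $R$ meets only sets whose net point is within $3R/2$ of its center. There are at most $48^\delta$ such net points.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:good}]
Write $\zeta=\zeta_{i+1}$ and $P=P_i$. For distinct points $x',y'$, the difference $\zeta(x')-\zeta(y')$ is a sum with independent uniform signs. It has at most $2\cdot16^\delta m(b+1)$ nonzero coefficients, each of absolute value at most $a\,d(x',y')$. By Hoeffding's inequality and $b+1\le3\log m$,
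\begin{equation}\label{eq:hoeffding}
\Pr\bigl[\zeta(x')-\zeta(y')\ge d(x',y')/4\bigr]\le\exp\Bigl(-\frac{\log m}{192\cdot16^\delta a_0^2}\Bigr).
\end{equation}

Suppose that $x\in w$ and $y\in Q$ violate the definition of a good cell. The function $\zeta$ is $\frac m2$-Lipschitz, so $d(x,y)>P/(10m)$. Choose $t=2^\ell P/(10m)$, with an integer $\ell\ge0$, such that $t\le d(x,y)<2t$. Since $D/P\le m2^{m^2}$, there are at most $2m^2$ possible values of $t$.

For each $t$, fix a $t/(8m)$-net of $Q$, and let $x',y'$ be net points nearest to $x,y$. Then
\[
\zeta(x')-\zeta(y')\ \ge\ \frac{d(x,y)}2-\frac t8\ \ge\ \frac{3\,d(x,y)}8\ \ge\ \frac{d(x',y')}4,
\]
and in particular $x'\neq y'$. Both $x'$ and $y'$ lie within $3t$ of $w$, whose diameter is at most $mP\le10m^2t$. By the packing bound there are $m^{O(\delta)}$ such pairs, counting all values of $t$. For sufficiently small $a_0=2^{-O(\delta)}$, a union bound over~\eqref{eq:hoeffding} shows that $w$ is bad with probability at most $1/m$.

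Now let $w$ be good and $x\in w$. Since $\xi_i$ is $\frac12$-Lipschitz, for both $j=i$ and $j=i+1$ we have
\[
\zeta_j(x)-\zeta_j(y)\le d(x,y)+P/20\qquad\text{for all }y\in Q.
\]
Hence $\zeta_j(x)-P/20\le f_j(x)\le\zeta_j(x)$. Subtracting the two cases gives $|f_i(x)-f_{i+1}(x)-\xi_i(x)|\le P/20$.
\end{proof}

\end{document}
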